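# Structurally unstable local bifurcations of planar vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that generic finite-parameter unfoldings of an isolated singular point of a planar vector field need not be structurally stable, even for weak topological equivalence. Numerical invariants occur in an open set of 18-parameter local families. In higher codimension, finitely many moduli do not suffice, and an unfolding is not determined by its full Taylor series. The proof counts sparkling saddle connections that are born from the singular point.

## 1. Introduction

### Previous results

Planar bifurcations are *local* (near a singular point), *semilocal* (near a polycycle) or *global*. The classical programme of the local theory [A] is to find a structurally stable model for the generic unfolding of each singular point of finite codimension, as in the Bogdanov–Takens bifurcation. If equivalences must depend continuously on the parameter, moduli occur in very simple families [MP, R]. One therefore uses weak equivalence, for which Arnold conjectured that generic families on the sphere are structurally stable [AAIS, §I.3.2.8]. The following is known.

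* **Global bifurcations.** Ilyashenko, Kudryashov and Schurov [IKS] found numerical invariants in three-parameter families and functional invariants in six-parameter families. Goncharuk, Kudryashov and Solodovnikov [GKS] gave further three-parameter examples. Goncharuk and Kudryashov [GK] found infinitely many numerical invariants with three parameters and functional invariants with five. These papers work with slightly strengthened forms of weak equivalence.
* **Semilocal bifurcations.** Dukov and Ilyashenko [DI] found a numerical invariant near a polycycle with five vertices. Ilyashenko [I] found a functional invariant with nine parameters.

In all these examples the unperturbed field already has a graph of separatrix connections. To my knowledge the local question has remained open: *is every generic finite-parameter unfolding of a planar singular point weakly structurally stable?* We show that it is not.

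### Statements

All fields and families are $C^\infty$. Let $\ell_1,\dots,\ell_n$ be pairwise non-proportional linear forms in $z=(x,y)$. Put $e_i=(\partial_y\ell_i,-\partial_x\ell_i)$, and let $\kappa_i>0$. For $c\in\mathbb R^n$ set $f_i=\ell_i-c_i$ and
$$X_c=\sum_{i=1}^n\kappa_i\Big(\prod_{j\ne i}f_j\Big)e_i,\qquad H=X_0 .$$
The field $X_c$ has degree $n-1$, invariant lines $f_i=0$, and first integral $G_c=\sum\kappa_i\log|f_i|$.

A germ $H+O(|z|^n)$ is called an **$n$-saddle with weights $\kappa_i$**. The weights are defined up to a common factor. Every homogeneous field of degree $n-1$ close to $H$ has $n$ invariant lines and is determined by its restrictions to them, so it has the same form. Thus $n$-saddles are open among germs with zero $(n-2)$-jet. One polar blow-up gives $2n$ hyperbolic saddles. Hence an $n$-saddle has $2n$ hyperbolic sectors and index $1-n$, and all $n$-saddles are topologically equivalent.

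These singular points have codimension
$$k=n(n-1)-2 .$$
Let $\mathcal U_n$ be the set of families $V=\{v_\alpha\}$, $\alpha\in\mathbb R^k$, such that

* $v_0$ is an $n$-saddle with pairwise distinct weights;
* the map sending $(z,\alpha)$ to the $(n-2)$-jet of $v_\alpha$ at $z$ is a local diffeomorphism at the origin.

We use representatives on $|z|,|\alpha|\le1$, with the $C^\infty$ topology. Every $k$-parameter family close to a member of $\mathcal U_n$ becomes, as a germ, a member of $\mathcal U_n$ after a small translation of $(z,\alpha)$. So $\mathcal U_n$ describes an open set of families. Let $\mathcal F$ be the space of families that vanish to infinite order along $\{\alpha=0\}$.

Two unfoldings $V,\tilde V$ are **weakly equivalent** if there are a germ of a homeomorphism $h:(\mathbb R^k,0)\to(\mathbb R^k,0)$ and homeomorphisms $\Phi_\alpha:U_\alpha\to\tilde U_\alpha$ taking oriented orbits of $v_\alpha$ to those of $\tilde v_{h(\alpha)}$. The open sets $U_\alpha,\tilde U_\alpha$ contain fixed neighbourhoods of $0$ and lie in fixed small discs (§2). No continuity of $\Phi_\alpha$ in $\alpha$ is assumed. An unfolding is **structurally stable** if every nearby family has, at some point near the origin, a germ weakly equivalent to it.

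*Generic* will refer to a Kupka–Smale condition stated in §2. It is residual in $\mathcal U_n$ and in each $V+\mathcal F$.

**Theorem 1 (numerical invariants).** *Let $n\ge5$. To each generic $V\in\mathcal U_n$ one can assign a finite set $\mathcal I(V)\subset(0,\infty)$ that is the same for weakly equivalent generic unfoldings. If the lines are numbered in cyclic order and $\kappa_1$ is the smallest weight, then*
$$\frac{\log(\kappa_a/\kappa_1)}{\log(\kappa_b/\kappa_1)}\in\mathcal I(V)\qquad(3\le a<b\le n-1).$$

**Corollary 2.** *For $n\ge5$, no member of $\mathcal U_n$ is structurally stable. Every nonempty open subset of $\mathcal U_n$ contains continuum many pairwise inequivalent unfoldings. For $n=5$ these are 18-parameter families.*

**Theorem 3 (finitely many moduli do not suffice).** *Let $n=2p\ge16$ and $V\in\mathcal U_n$. Suppose that the weights of some $p$ consecutive lines all exceed the other $p$ weights. Let $\{W^s\}_{s\in\mathbb R^q}$ be any smooth finite-dimensional family of members of $\mathcal U_n$. Then for a residual set of $Y\in\mathcal F$, the unfolding $V+Y$ is generic and is not weakly equivalent to any generic $W^s$.*

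*In particular, every equivalence class is meagre in $V+\mathcal F$. So $V$ is not determined by its Taylor series, let alone by a finite jet.*

I do not claim that these codimensions are minimal.

### Method

The starting idea comes from the work of Goncharuk, Ilyashenko and Solodovnikov on parabolic cycles [GIS]. An equivalence must preserve the order of the sparkling saddle connections of Malta and Palis [MP], and hence their winding numbers up to a constant. An unfolding can therefore remember smooth data that its unperturbed phase portrait does not show.

We compare two winding numbers using the "glasses" of [GKS]. As in [GK, DI], the measuring configuration is generated by a more degenerate one.

It is not enough to shrink a global example into a local family. Its invariant would vary along a stratum of the parameter space, and an equivalence could slide along that stratum. The main new ingredient is a topologically recognizable stratum on which the characteristic numbers of the saddles tend to the ratios $\kappa_i/\kappa_j$ (§§4–5).

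## 2. Preliminaries

A *saddle* is a singular point topologically equivalent to a linear saddle. A *connection* is an orbit from a saddle to a saddle, possibly the same one. The *characteristic number* $\lambda_S$ of a hyperbolic saddle $S$ is the modulus of the stable eigenvalue divided by the unstable one. We write $a\asymp b$ when $a/b$ is bounded above and below by positive constants.

**Lemma 4.** *There is $\eta>0$ with the following property. Suppose that*
$$|w-H|+|z|\,|D(w-H)|<\eta|z|^{n-1}\tag{1}$$
*in a compact annulus centred at $0$. Then every critical point of $|z|$ along an orbit of $w$ in the annulus is a strict minimum, and no semi-orbit stays in the annulus.*

*Proof.* On the invariant lines, $H$ is radial and vanishes only at $0$. Elsewhere $G_0$ has negative definite Hessian, and $\langle\nabla G_0,z\rangle=\sum\kappa_i>0$. In particular $H\neq0$ there.

Where $H$ is tangent to a circle, $z$ is a positive multiple of $\nabla G_0$. Differentiating $G_0$ twice along the orbit gives $\langle\nabla G_0,\ddot z\rangle>0$, so $(|z|^2)''>0$. This property is $C^1$-open and scale invariant, which proves the first claim.

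Along a semi-orbit staying in the annulus, $|z|$ would be eventually monotone. Its limit set would be an invariant subset of a circle, contradicting the first claim. ∎

A closed disc $B$ centred at $0$ is **small** if $v_0$ satisfies (1) on $B\setminus\{0\}$. We follow orbits only until they leave $B$. The union $K_\alpha$ of the complete orbits of $v_\alpha$ in $B$ shrinks to $0$ as $\alpha\to0$. Hence a weak equivalence maps $K_\alpha$ onto $\tilde K_{h(\alpha)}$ for small $\alpha$. It therefore preserves saddles, connections, limit sets, and the property that a separatrix leaves the disc.

The *splitting* of a connection between hyperbolic saddles is the signed distance between its two separatrices on a cross-section. It is a smooth function of the parameter. Call $V$ **generic** if the following hold for every $\alpha\ne0$ and every finite set of connections between hyperbolic saddles of $v_\alpha$.

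* **(G1)** Their splittings have independent differentials at $\alpha$.
* **(G2)** On the local manifold where these splittings vanish, almost every field has no further connection and has only hyperbolic singular points and closed orbits.

**Lemma 5.** *Generic families are residual in $\mathcal U_n$ and in every $V+\mathcal F$.*

*Proof.* A perturbation supported near $\alpha$ and near one point of a connection changes its splitting and none of the others. In the same way one can independently change the return map $P$ of a closed orbit, or the 1-jet at a non-hyperbolic singular point. These perturbations lie in $\mathcal F$.

Apply the transversality theorem in countably many charts. For a residual set of families, each of the following systems is satisfied transversally wherever it is satisfied:

1. the chosen splittings vanish;
2. they vanish, $v_\alpha(z)=0$, and $Dv_\alpha(z)$ lies in a given stratum of the non-hyperbolic matrices;
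3. they vanish and $P_\alpha(x)=x$.

The first gives (G1). The first two show that a further connection or a non-hyperbolic singular point occurs in positive codimension in the manifold of (G2). For the third, non-hyperbolic closed orbits are critical points of the projection of the solution set to that manifold. Sard's theorem completes (G2). ∎

The following estimates are standard. We include a proof for convenience.

**Lemma 6.** *Let $d_\beta$ be the transition map past a hyperbolic saddle with characteristic number $\lambda(\beta)$, in smooth coordinates on cross-sections that vanish on the separatrices. Then $E(t,\beta)=-\log d_\beta(e^{-t})$ satisfies, locally uniformly in $\beta$ as $t\to\infty$,*
$$E=\lambda(\beta)t+O(1),\qquad \partial_tE=\lambda(\beta)+o(1),\qquad \partial_\beta E=O(t).\tag{2}$$
*In particular $d(x)\asymp x^\lambda$ and $d'(x)\asymp x^{\lambda-1}$.*

*Proof.* Straighten the separatrices and change time to get $\dot x=x$, $\dot y=-y\,a(x,y)$. Multiplying $y$ by $\exp\int_0^x(a(s,0)-\lambda)\,ds/s$ makes $a(x,0)=\lambda$. Linearizing the equation on the $y$-axis then makes $a(0,y)=\lambda$ as well. These changes are smooth in $\beta$. After scaling, $a=\lambda+xy\,g$ on the unit square, with $|g|\le\lambda/2$.

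Put $\tau=\log x$ and $Y=-\log y$. The orbit from $(e^{-t},1)$ solves
$$dY/d\tau=\lambda+xy\,g,\qquad Y(-t)=0 .$$
Along it $xy\le e^{-ct}$ for $-t\le\tau\le0$, with some $c>0$. The right side has $Y$-derivative $O(e^{-ct})$ and bounded $\beta$-derivative. This equation and its variational equations give (2) for $Y(0)$. Smooth changes of the sections and their coordinates preserve (2). ∎

## 3. Counting sparkling connections

Call $\beta\ne0$ a **glasses point** if all saddles of $v_\beta$ are hyperbolic with characteristic numbers different from $1$, the number of saddles is constant near $\beta$, and the following hold.

1. There are exactly three connections: a loop $\gamma_L$ at a saddle $L$, a loop $\gamma_R$ at a saddle $R\ne L$, and a *bridge* from $L$ to $R$.
2. The sector at $L$ between the end of $\gamma_L$ and the bridge lies on the same side of the bridge as the sector at $R$ between the bridge and the beginning of $\gamma_R$.
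3. Exactly one separatrix winds onto $\gamma_L$ in forward time, and exactly one winds onto $\gamma_R$ in backward time.
4. Every remaining unstable separatrix leaves $B$ or tends to an asymptotically stable singular point or closed orbit. The same holds for the remaining stable separatrices in reversed time.

Conditions 1–4 are topological. By condition 3, $\lambda_L>1>\lambda_R$. Put
$$\nu(\beta)=\frac{\log\lambda_L}{\log(1/\lambda_R)} .$$

The next proposition adapts the theorem of [GKS]. We need a version in which the equivalence is not assumed to follow marked separatrices.

**Proposition 7.** *If a weak equivalence of generic unfoldings sends a glasses point $\beta_0$ to a glasses point, then $\nu(\beta_0)=\tilde\nu(h(\beta_0))$.*

*Proof.* We work near $\beta_0$. Put $\lambda_1=\lambda_L$ and $\lambda_2=1/\lambda_R$. By (G1), the splittings $\sigma_1,\sigma_2,\sigma_3$ of $\gamma_L$, $\gamma_R$ and the bridge extend to coordinates $(\sigma_1,\sigma_2,\sigma_3,\xi)$. Choose them so that the return map along $\gamma_L$ is
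$$x\mapsto D_\beta(x)-\sigma_1\qquad(x>0),$$
where $x=0$ is the stable separatrix and $D_\beta$ satisfies Lemma 6. Do the same for $\gamma_R$ in reversed time.

*Step 1: a topologically defined submanifold.* Let $\Sigma$ be the set of nearby parameters for which two connections have the same initial saddle and the same terminal saddle.

The separatrices in condition 4 cannot become connections: they still leave $B$, or they are trapped in a region without saddles. The winding separatrices belong to saddles on the monodromic sides of the loops, so these saddles are different from $L$ and $R$. Thus only $L$ can have two outgoing connections, and only $R$ can have two incoming ones. It follows that $h(\Sigma)=\tilde\Sigma$ as germs, and that $\Phi_\beta$ sends $L,R$ to $\tilde L,\tilde R$ for $\beta\in\Sigma$.

Take a short cross-section of the bridge. An orbit crossing it stays near $\gamma_R$ until it either follows the free unstable separatrix of $R$ or crosses a closed transversal on the monodromic side of $\gamma_R$. In either case it never returns to the section or to $L$.

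A double connection requires $\sigma_1,\sigma_2>0$. Write $\sigma_i=e^{-s_i}$. The two unstable separatrices of $L$ then cross the section at distance $e^{-E_1(s_1,\beta)}$ from each other. For the two stable separatrices of $R$ the distance is $e^{-E_2(s_2,\beta)}$. Here $E_i$ satisfies (2) with $\lambda_i$. By condition 2,
$$\Sigma=\{\sigma_3=0,\ E_1(s_1,\beta)=E_2(s_2,\beta)\}.$$

Fix $\xi$ and a large $s_1$. The function $E_1-E_2$ changes sign as $s_2$ increases. At any zero we have $s_1\asymp s_2$, so by (2) its total derivatives in $s_1$ and $s_2$ are $\lambda_1+o(1)$ and $-\lambda_2+o(1)$. Hence the zero is unique, and $\Sigma$ has coordinates $(s,\xi)$ with $s=s_1$. On $\Sigma$,
$$s_2\asymp s,\qquad \partial\beta/\partial s=O(e^{-cs}).\tag{3}$$
Here and below $c$ denotes some positive constant.

*Step 2: the winding number.* Fix a crossing $x_0(\beta)>0$ of the separatrix winding onto $\gamma_L$, depending smoothly on $\beta$ and sufficiently close to the loop. In particular $D(x)\le x/2$ on $(0,x_0]$. Put
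$$x_{j+1}=D(x_j)-\sigma_1,\qquad t_j=-\log x_j,$$
and let $m_1(\beta)$ be the first index $m$ with $x_m\le0$.

Let $J$ be the last index with $x_J\ge\sigma_1$. For $j<J$ we have $x_{j+1}\le D(x_j)\le2x_{j+1}$, so $t_{j+1}=\lambda_1t_j+O(1)$. Hence $t_J\asymp\lambda_1^J$. The inequalities $\sigma_1\le x_J$ and $D(x_J)<2\sigma_1$ give $s\asymp t_J$. Also $m_1\in\{J+1,J+2\}$. Therefore
$$m_1\log\lambda_1(\beta)=\log s+O(1).$$
Define $m_2$ in the same way at $\gamma_R$. By (3),
$$m_2/m_1\to\nu(\beta_0)\qquad\text{as }\beta\to\beta_0\text{ in }\Sigma.\tag{4}$$

*Step 3: the order of the connections.* Let $\mathcal C\subset\Sigma$ be the set where $L$ has an incoming connection. By Step 1, this connection can only be the winding separatrix. So $\mathcal C$ is the union of the sets $\mathcal C_m=\{x_m=0\}$. The function $m_1$ is locally constant off $\mathcal C$, and takes only the values $m$ and $m+1$ near $\mathcal C_m$.

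At a point of $\mathcal C_m$, differentiate with respect to $s$ along $\Sigma$. With $E=-\log D(e^{-t})$,
$$t_{j+1}'=\frac{D(x_j)}{x_{j+1}}\big(\partial_tE\;t_j'+\partial_\beta E\;\beta'\big)-\frac{\sigma_1}{x_{j+1}}\qquad(j\le m-2).$$
The first fraction is at most $2$. The last is $O(e^{-cs})$, because $x_{j+1}\ge x_{m-1}\asymp\sigma_1^{1/\lambda_1}$. By (2) and (3),
$$|t_{j+1}'|\le C|t_j'|+O(e^{-cs}),\qquad t_0'=O(e^{-cs}).$$
Since $m=O(\log s)$, we get $t_{m-1}'=o(1)$. Therefore
$$\frac{\partial}{\partial s}\log\frac{D(x_{m-1})}{\sigma_1}=1+o(1)>0 .$$

So for fixed $\xi$, the function $m_1$ increases by one at each point of $\mathcal C$. For large $m$, the sets $\mathcal C_m$ are consequently successive graphs over a fixed ball in $\xi$, and the slabs between them are connected.

*Step 4: comparison.* We have $h(\mathcal C)=\tilde{\mathcal C}$. Hence $\tilde m_1\circ h$ is constant on each slab and changes by at most one between consecutive slabs. This gives $\tilde m_1\circ h\le m_1+O(1)$. Applying the same argument to $h^{-1}$ gives $\tilde m_1\circ h=m_1+O(1)$ near $\beta_0$. Likewise $\tilde m_2\circ h=m_2+O(1)$. Now (4) proves the proposition. ∎

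## 4. Webs of connections

An **$n$-web** of a field in $B$ is a system of $n$ simple invariant arcs with the following properties. Any two arcs meet exactly once, crossing at a saddle called a *vertex*, and no three meet. Each arc consists of $n-1$ vertices, $n-2$ connections, and two separatrices that leave $B$.

The faces of a web can be coloured alternately black and white. Incoming and outgoing separatrices alternate around each vertex, and the web is connected. Hence *the flow has the same colour on its left along every edge*. Two consequences will be used:

* the boundary of each bounded face is a directed cycle;
* along any curve that crosses the web transversally away from the vertices, the directions in which the flow crosses the curve alternate.

Call $\alpha\ne0$ a **web point** if $v_\alpha$ has an $n$-web and all fields with nearby parameters have exactly $n(n-1)/2$ saddles. Weak equivalences preserve web points.

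**Proposition 8.** *Let $V\in\mathcal U_n$, $n\ge3$, and suppose that no three of the lines $f_i=0$ meet. Then there are web points $\alpha\to0$ at which $v_\alpha$, after translation and rescaling, converges to $X_c$, and the web converges to the line arrangement. All singular points of these fields are nondegenerate. At the vertex with stable line $i$ and unstable line $j$, the characteristic number tends to $\kappa_i/\kappa_j$.*

*Proof.* The vertices of the arrangement are hyperbolic saddles of $X_c$. Their characteristic numbers are as stated, as one sees from the first integral. The $n(n-2)$ bounded edges are connections. The other zeros of $X_c$ are nondegenerate maxima of $G_c$.

Let $\mathcal P$ be the space of polynomial fields of degree at most $n-2$. We claim that *the splittings of the bounded edges of $X_c+Y$, $Y\in\mathcal P$, have independent differentials at $Y=0$.*

Let $b_i$ be the normal component of $Y$ on the $i$-th line. It is a polynomial of degree at most $n-2$ in one variable. Suppose all $b_i$ vanish. Then $Y$ vanishes at the $n-1$ vertices on each line, hence on each line, hence identically. Both spaces have dimension $n(n-1)$, so $Y\mapsto(b_1,\dots,b_n)$ is an isomorphism.

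By Melnikov's formula, the derivative of the splitting of an edge on line $i$ is the integral of $b_i$ over that edge against a weight of constant sign. If all $n-2$ such integrals on the line vanish, then $b_i$ has at least $n-2$ zeros. So these integrals define an isomorphism from polynomials of degree at most $n-3$ onto $\mathbb R^{n-2}$. This proves the claim.

Now take $Y\in\mathcal P$ near $X_c-H$ and a small $r>0$. By the definition of $\mathcal U_n$, there is $(z_0,\alpha)=O(r)$ such that the $(n-2)$-jet of $v_\alpha(z_0+z)$ at $z=0$ is $r^{n-1}Y(z/r)$. Then
$$r^{1-n}v_\alpha(z_0+rz)=H(z)+Y(z)+O(r),$$
and this family is smooth in $(r,Y,z)$ up to $r=0$. By the claim and the implicit function theorem, there is $Y(r)\to X_c-H$ for which all bounded edges persist.

For a large fixed $C$ and small $r$, the field $v_\alpha(z_0+z)$ satisfies (1) from $|z|=Cr$ out to slightly beyond the radius of $B$. By Lemma 4 it has no zeros there, and the $2n$ free separatrices leave $B$. In $|z|\le Cr$ its zeros continue those of $X_c$. Thus $\alpha$ is a web point. ∎

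## 5. Every web remembers the weights

An equivalence might send the web points just constructed to other web points. The following proposition controls all of them.

**Proposition 9.** *Let $u$ be an $n$-saddle, $n\ge2$, with weights $\kappa_i$ and small disc $B$. Suppose that $u_m\to u$ in $C^\infty(B)$ and that each $u_m$ has an $n$-web. Then for large $m$ all vertices are hyperbolic, and their characteristic numbers approach the set $\{\kappa_i/\kappa_j:i\ne j\}$.*

*Proof.* It suffices to choose a vertex $q_m$ for each $m$ and prove the assertion for $q_m$ along a subsequence. All vertices and connections tend to $0$, by Lemma 4. We use induction on $n$. For $n=2$, the point $0$ is a hyperbolic saddle of $u$ and the assertion is clear. Let $n\ge3$.

*Step 1: the arcs are almost straight.* We count contacts with straight lines, a classical device for quadratic systems.

Fix a small $\delta>0$. Call a direction *oblique* if it makes an angle at least $\delta$ with every line $\mathbb Re_i$. Choose $\rho$ so small that the following hold in the disc $B_\rho$ of radius $\rho$.

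* The separatrices of $u$ cross $\partial B_\rho$ transversally, within angle $\delta/2$ of the lines $\mathbb Re_i$.
* For every oblique unit vector $w$, the function $\partial_w^{\,n-1}(w\wedge u)$ has no zero.

The second requirement can be met because the value at $0$ is $(n-1)!\,w\wedge H(w)\ne0$. By Rolle's theorem, for large $m$ the normal component of $u_m$ has at most $n-1$ zeros on any oblique chord of $B_\rho$.

Cut each arc at its first exits from $B_\rho$. A limit of outgoing endpoints has its backward $u$-orbit in $B_\rho$, so it lies on an unstable separatrix of $u$. Similarly, limits of incoming endpoints lie on stable separatrices. Incoming and outgoing endpoints alternate around the circle, so exactly one endpoint lies near each of the $2n$ separatrices.

Each arc crosses every other arc once, so it has $n-1$ endpoints on either side. We can therefore number the arcs $\Lambda_1,\dots,\Lambda_n$ so that the ends of $\Lambda_i$ lie near the two opposite rays of $\mathbb Re_i$.

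Choose $\rho'\ll\rho$ so that every oblique line meeting $B_{2\rho'}$ separates the ends of each arc. Suppose such a line avoids the vertices and is transversal to the web. The crossing directions alternate, so the normal component vanishes between consecutive crossings. Thus there are at most $n$ crossings, and the line meets each arc exactly once.

In fact no oblique line meeting $B_{\rho'}$ contains two points of $\Lambda_i$. The subarc between two such points could not lie in the line, since the normal component has finitely many zeros. So all nearby parallel lines on one side would meet $\Lambda_i$ twice. By Sard's theorem almost all of them are transversal to the web, which is a contradiction.

Fix $a\in\Lambda_i\cap B_{\rho'}$ and move a second point along $\Lambda_i\setminus\{a\}$ to an end. The chord joining them is never oblique. Hence *every chord of $\Lambda_i$ with an endpoint in $B_{\rho'}$ makes an angle less than $\delta$ with $\mathbb Re_i$.*

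*Step 2: rescaling.* Write
$$u_m(q_m+z)=\sum_{j=1}^{n-1}P_{m,j}(z)+O(|z|^n),$$
with $P_{m,j}$ homogeneous of degree $j$. Then $P_{m,n-1}\to H$, and
$$r_m:=\max_{1\le j\le n-2}\|P_{m,j}\|^{1/(n-1-j)}\to0 .$$
We have $r_m>0$, since otherwise $q_m$ would have index $1-n\ne-1$. Along a subsequence,
$$Z_m(z):=r_m^{1-n}u_m(q_m+r_mz)\to Z$$
in $C^\infty$ on compact sets. The limit $Z$ is a polynomial field with top part $H$, and $Z\ne H$ by the choice of $r_m$.

Since $|H(z)|\asymp|z|^{n-1}$, all vertices lie within $O(r_m)$ of $q_m$. Apply Step 1 with $\delta\to0$. Along a further subsequence, the rescaled arcs converge in $C^1$ on compact sets to lines $f_i=\ell_i-c_i=0$. These lines are invariant under $Z$. Several of them may pass through one point.

*Step 3: $Z=X_c$.* Consider a point where exactly $p\ge2$ of the lines meet, and take it temporarily as the origin. We show that $Z$ vanishes there to order at least $p-1$.

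The crossing directions of the web alternate along small circles about this point. In the limit, the radial component of $Z$ is alternately $\ge0$ and $\le0$ on the $2p$ rays.

Suppose that the lowest homogeneous part $Q\ne0$ of $Z$ has degree at most $p-2$. Then $z\wedge Q$ has degree at most $p-1$ and vanishes on $p$ lines, so it is zero. Thus $Q=g(z)z$, where $g$ is homogeneous of degree less than $p-1$.

Restrict $g$ to an affine line crossing $p$ consecutive rays. Its divided difference at the $p$ crossing points is zero. By the weak alternation of signs, all terms of this divided difference have the same sign, so they all vanish. Hence $g=0$, a contradiction.

On the $i$-th line, $Z$ is therefore $e_i$ times a polynomial of degree $n-1$ divisible by $\prod_{j\ne i}f_j$. Its leading coefficient is determined by $H$, so $Z=X_c$ on this line. The difference $Z-X_c$ has degree less than $n$ and vanishes on $n$ lines. Hence $Z=X_c$.

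*Step 4: induction.* Let $p$ be the number of limit lines through the origin. We have $p\ge2$ because $q_m$ is a vertex, and $p<n$ because $X_c\ne H$. The formula for $X_c$ shows that its germ at $0$ is a $p$-saddle whose weights are those of these $p$ lines. In a small disc for this germ, the corresponding arcs form a $p$-web of $Z_m$. Rescaling does not change hyperbolicity or characteristic numbers, so the induction hypothesis finishes the proof. ∎

## 6. Webs generate glasses

A **chain** in a web consists of five distinct bounded faces $F_1,\dots,F_5$ and four distinct vertices $M,L,R,N$, such that consecutive faces occupy opposite corners at the indicated vertices:
$$F_1\ \overset{M}{\text{—}}\ F_2\ \overset{L}{\text{—}}\ F_3\ \overset{R}{\text{—}}\ F_4\ \overset{N}{\text{—}}\ F_5 .$$
These faces have the same colour, so they share no edges.

**Proposition 10.** *Let $\alpha$ be a web point of a generic family. Suppose that its vertices are hyperbolic, with characteristic numbers different from $1$, and that it has a chain with*
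$$\lambda_L>1,\qquad\lambda_L\lambda_M>1,\qquad\lambda_R<1,\qquad\lambda_R\lambda_N<1.\tag{5}$$
*Then $\alpha$ is a limit of glasses points whose loops are at the continuations of $L$ and $R$.*

*Proof.* We use the following *joining* operation. Consider a set of connections containing $e$, which ends at a saddle $S$, and $e'\ne e$, which starts at $S$. By (G1) their splittings can be varied independently. Keep all other splittings zero. Give $\sigma_e$ a small value, with the sign that makes the unstable separatrix of $e$ turn towards $e'$ at $S$. This separatrix then follows the unstable separatrix of $S$ at distance $O(|\sigma_e|^{\lambda_S})$. By the intermediate value theorem, some small value of $\sigma_{e'}$ makes it hit the terminal saddle of $e'$.

Thus an arbitrarily small change of parameter replaces $e,e'$ by one connection passing near $S$, and keeps the other chosen connections. We do this finitely many times, each change being small enough to preserve the open properties already obtained.

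Say that the faces $F_i$ lie to the left of the flow. Joining along $\partial F_3$ gives a bridge from $L$ to $R$. Joining along $\partial F_2$ and $\partial F_1$ gives connections
$$a:L\to M,\qquad b:M\to M,\qquad c:M\to L .$$
All these turns are to the left, so the bypassed vertices lie outside the discs bounded by $a\cup c$ and by $b$.

Next join $a$ to $b$. This is a right turn at $M$. The new connection $a'$ runs to the right of the released unstable separatrix of $M$ and ends at $M$. Hence that separatrix returns near $M$ on the $F_1$ side of the stable separatrix. Its first turn, a transversal segment and a piece of the stable separatrix bound a forward invariant region close to $F_1$. The separatrix is trapped in this region, away from $L$.

Finally join $a'$ to $c$, again by a right turn at $M$. We obtain a loop $\gamma_L$. Its monodromic side is its interior, and $M$ is the only saddle inside it.

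We claim that the second released unstable separatrix of $M$ winds onto $\gamma_L$. Let $\varepsilon$ be the distance, created by the last joining, between $\gamma_L$ and the stable separatrix of $M$ on a fixed section. The released separatrix reaches a section before $L$ inside the loop, at distance $\asymp\varepsilon^{\lambda_M}$ from it.

Take any orbit on this side at distance $x=O(\varepsilon^{\lambda_M})$. After passing $L$, its distance from the loop is $O(x^{\lambda_L})$, which is $o(\varepsilon)$ by (5). It therefore passes $M$ on the same side as the loop. By Lemma 6 it returns at distance
$$O(\varepsilon^{\lambda_M-1}x^{\lambda_L})=x\cdot O(\varepsilon^{\lambda_L\lambda_M-1})<x/2 .$$
This proves the claim. The trapping and the winding both persist under small perturbations that keep the loop.

Carry out the same construction in reversed time on $F_4$ and $F_5$ to obtain $\gamma_R$. The two sectors in condition 2 both lie to the right of the bridge.

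By (G2), move the parameter slightly, keeping the two loops and the bridge, so that there are no other connections and all singular points and closed orbits are hyperbolic. Conditions 1–3 now hold. The only polycycles are the attracting loop $\gamma_L$ and the repelling loop $\gamma_R$, so the Poincaré–Bendixson theorem gives condition 4. ∎

## 7. Proofs of the main results

Let $V\in\mathcal U_n$ be generic. The weights are distinct, so Proposition 9 shows that near any sufficiently small web point $\alpha$, all saddles are hyperbolic with characteristic numbers different from $1$.

Let $I(\alpha)$ be the set of limits of $\nu(\beta)$ and of $1/\nu(\beta)$ along sequences of glasses points $\beta\to\alpha$. Each element has the form $|\log\lambda_S|/|\log\lambda_{S'}|$ for two vertices $S,S'$ of the web.

A weak equivalence of generic unfoldings preserves web points. Near small web points it also preserves glasses points, because the hyperbolicity requirements hold automatically there. Proposition 7 gives
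$$I(\alpha)=\tilde I(h(\alpha))\qquad\text{for all sufficiently small web points }\alpha.\tag{6}$$

### Proof of Theorem 1

Let $\mathcal I(V)$ be the set of limits of sequences $\nu_m\in I(\alpha_m)$, where $\alpha_m\to0$ are web points. It is invariant by (6). By Proposition 9 it is contained in the finite set of numbers
$$\frac{|\log(\kappa_i/\kappa_j)|}{|\log(\kappa_{i'}/\kappa_{j'})|},\qquad i\ne j,\ i'\ne j'.$$

It remains to produce the stated elements. We arrange the five lines numbered $1,2,a,b,n$ as a pentagram. Let their normal angles be $\theta_1<\dots<\theta_5<\theta_1+\pi$, and put $\theta_{i+5}=\theta_i+\pi$. Circumscribe about a circle the pentagon with outer normals $\theta_1,\theta_3,\theta_5,\theta_7,\theta_9$. The two sides adjacent to the side on line $1$ lie on lines $a$ and $b$.

Since $\theta_{i+4}-\theta_i<\pi$, the two lines adjacent to any side meet beyond that side. So the five faces across the sides of the pentagon are bounded. Consecutive ones occupy opposite corners at the vertices of the pentagon. Place the other $n-5$ lines far away, in general position, and apply Proposition 8.

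The flow runs around the pentagon. Interchanging the names $a,b$ if necessary, it passes in order along sides with weights $\kappa',\kappa_a,\kappa_1,\kappa_b,\kappa''$. Let $M,L,R,N$ be the four vertices between these sides. Together with the five adjacent faces they form a chain. As $\alpha\to0$,
$$\lambda_L\to\frac{\kappa_a}{\kappa_1},\qquad\lambda_L\lambda_M\to\frac{\kappa'}{\kappa_1},\qquad\lambda_R\to\frac{\kappa_1}{\kappa_b},\qquad\lambda_R\lambda_N\to\frac{\kappa_1}{\kappa''}.$$
Since $\kappa_1$ is the smallest weight, (5) holds. By Proposition 10, the number $\log(\kappa_a/\kappa_1)/\log(\kappa_b/\kappa_1)$ and its reciprocal belong to $\mathcal I(V)$. ∎

### Proof of Corollary 2

Given $V\in\mathcal U_n$, vary $\kappa_3$ in a short interval by adding a small homogeneous field of degree $n-1$. Make each resulting family generic by adding a small element of $\mathcal F$, which does not change the weights.

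The number $\log(\kappa_3/\kappa_1)/\log(\kappa_4/\kappa_1)$ runs over an interval. By Theorem 1, it takes only finitely many values on the generic members of one equivalence class. So there are continuum many classes arbitrarily close to $V$.

Moving the base point does not restore stability. For a member of $\mathcal U_n$ close to $V$, the origin is the only nearby point $(z,\alpha)$ where the $(n-2)$-jet vanishes. At an isolated singular point with nonzero $(n-2)$-jet, some component of the field has at most $2(n-2)$ zeros on small circles. The index then has modulus at most $n-2$, so the point is not topologically an $n$-saddle. ∎

### Proof of Theorem 3

By (G1), web points lie on manifolds of dimension $k-n(n-2)=n-2$. We construct webs at which $I(\alpha)$ contains more than $n-2$ independent numbers.

*A grid.* Choose linear coordinates in which the $p$ lines of larger weight have positive slopes and the others have negative slopes. Draw the first group through $(-1,0)$ and the second through $(1,0)$. In the coordinates $\big((1+x)/y,\,(1-x)/y\big)$ on $\{y>0\}$, they form a rectangular grid with $p\times p$ vertices. Translate the lines slightly to general position. The cells of the grid remain faces.

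Consider the web points given by Proposition 8 for this arrangement, and call them *grid points*. A given line is alternately the stable and the unstable line of its successive vertices. So at small grid points the inequalities $\lambda>1$ and $\lambda<1$ alternate over the grid like the colours of a chessboard.

Take adjacent vertices $L,R$ in the central $(p-4)\times(p-4)$ block, with $\lambda_L>1>\lambda_R$. Let $F_3$ be a cell containing the edge between them. Continue the diagonal of $F_3$ through $L$ by two cells $F_2,F_1$, and its diagonal through $R$ by two cells $F_4,F_5$. This is a chain with $\lambda_M>1>\lambda_N$, so (5) holds. For a generic family, Proposition 10 gives
$$|\log\lambda_L|/|\log\lambda_R|\in I(\alpha).$$

Use the edges of a spanning tree of the central block. We obtain a vector $\Psi(\alpha)\in\mathbb R^d$, where
$$d=(p-4)^2-1>2p-2=n-2\qquad(p\ge8).$$
Its components lie in $I(\alpha)$ and are independent functions of the characteristic numbers. Fix an integer $J$ with
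$$Jd>q+J(n-2).$$

*The values available to the families $W^s$.* Consider tuples $(s,\alpha_1,\dots,\alpha_J)$ such that each field $w^s_{\alpha_i}$ has $n(n-2)$ connections between hyperbolic saddles, with splittings independent as functions of $\alpha_i$. These tuples lie on countably many manifolds of dimension $q+J(n-2)$.

Let $T\subset\mathbb R^{Jd}$ consist of all vectors obtained from such a tuple by choosing, at each $\alpha_i$, $d$ positive ratios $|\log\lambda_S|/|\log\lambda_{S'}|$. It is covered by countably many smooth images of manifolds of dimension less than $Jd$. Hence $T$ is meagre.

*Avoiding these values.* Fix an integer $j\ge1$ and a generic $V_*\in V+\mathcal F$. Choose distinct small grid points $\alpha_1,\dots,\alpha_J$ of $V_*$ with $|\alpha_i|<1/j$. Through each, fix a slice of dimension $n(n-2)$ transversal to the manifold on which the web persists. Every $V'\in V+\mathcal F$ near $V_*$ has a unique nearby point $\alpha_i(V')$ on the slice at which this web persists. We also call these points grid points. The map
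$$V'\mapsto\big(\Psi(\alpha_1(V')),\dots,\Psi(\alpha_J(V'))\big)\in\mathbb R^{Jd}$$
is continuous.

This map is also open. At a vertex, straighten the separatrices and add a small multiple of $y\,\partial_y$, cut off near that vertex and near $\alpha_i(V')$. This perturbation belongs to $\mathcal F$. It preserves the web and the points $\alpha_i(V')$, and it changes exactly one of the characteristic numbers involved. So all of them can be varied independently.

The preimage of $T$ is therefore meagre near $V_*$. Generic families $V_*$ are dense, and there are countably many $j$. Hence a residual set of $V'\in V+\mathcal F$ has the following property: $V'$ is generic, and it has $J$-tuples of grid points arbitrarily close to $0$ with
$$(\Psi(\alpha_1),\dots,\Psi(\alpha_J))\notin T .$$

Suppose that such a $V'$ were weakly equivalent to a generic $W^s$. For a sufficiently small tuple, the points $h(\alpha_i)$ would be web points of $W^s$, with hyperbolic vertices and independent splittings. By (6), each component of $\Psi(\alpha_i)$ would be a ratio $|\log\lambda_S|/|\log\lambda_{S'}|$ at $h(\alpha_i)$. The vector would then belong to $T$, a contradiction.

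For the last assertion of the theorem, consider an equivalence class. If it has no generic member in $V+\mathcal F$, it is meagre there by Lemma 5. Otherwise apply what was just proved with $q=0$ and $W$ equal to such a member. ∎
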